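\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{conjecture}{Conjecture}
\newtheorem{opq}{Open Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\D}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tO}{\widetilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\avg}{avg}

\title{The Density Thresholds for the Random Greedy Edge Coloring Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the process that colors the edges of a graph as they arrive, giving each edge a uniformly random legal color from a palette of size $(1+\eps)\D$. Dudeja, Goswami and Saks proved that it succeeds in every order on $n$-vertex graphs with $\D=\Omega(n)$. We determine how far this assumption can be lowered. If the graph and the order are fixed in advance then $\D\ge n^{1/2+o(1)}$ suffices, and against an adaptive adversary $\D\ge n^{2/3+o(1)}$ suffices. Both exponents are best possible. We use the differential equations method, replacing the usual Gr\"onwall estimate by a random walk representation of the errors.
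\end{abstract}

\section{Introduction}

An \textbf{edge coloring} of a graph is a partition of its edges into matchings. In the online problem the edges of a simple graph with $n$ vertices and maximum degree at most $\D$ arrive one by one, and each must be colored on arrival. A color is \textbf{free} at a vertex if no edge at that vertex has received it. The natural random greedy algorithm, which we call the \textbf{coloring process}, is the following.

\begin{center}
\fbox{\parbox{0.85\textwidth}{\textsc{coloring process} with palette $[K]$.\\
When an edge $uv$ arrives, give it a color chosen uniformly at random from those free at both $u$ and $v$. If there is no such color, the process \textbf{fails}.}}
\end{center}

An \textbf{oblivious} adversary fixes the graph and the order beforehand. An \textbf{adaptive} adversary chooses each edge after seeing the colors of the earlier ones.

\subsection{Oblivious adversaries}

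The process was proposed by Bar-Noy, Motwani and Naor \cite{BMN}, together with the following conjecture (see also \cite{DGS,BSVW25}).

\begin{conjecture}[Bar-Noy, Motwani, Naor]\label{conj}
If $\D=\omega(\log n)$, then the coloring process with $(1+o(1))\D$ colors succeeds with high probability against every oblivious adversary.
\end{conjecture}

For forests the conjecture follows from symmetry and independence. Dudeja, Goswami and Saks \cite{DGS} proved it when the order is uniformly random. For arbitrary orders they proved it when $n\le M\D$ with $M$ constant, and gave a slight strengthening of that result. They also raised the problem of weakening this density assumption. Our first theorem replaces $n$ by roughly $\sqrt n$.

\begin{theorem}\label{thm:obl}
There is an absolute constant $C$ such that the following holds for all large $n$. Let $0<\eps<1$ and $K\ge(1+\eps)\D$, and suppose that
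\[
n^{1/2}(\eps^{-1}\log n)^C\le \D\le n.
\]
Then against any oblivious adversary the coloring process succeeds with probability at least $1-n^{-10}$.
\end{theorem}

\subsection{Adaptive adversaries}

The dense result of \cite{DGS} also holds for adaptive adversaries. Here the exponent is different.

\begin{theorem}\label{thm:ada}
The conclusion of Theorem \ref{thm:obl} holds against any adaptive adversary if its assumption on $\D$ is replaced by
\[
n^{2/3}(\eps^{-1}\log n)^C\le \D\le n.
\]
\end{theorem}

Since $\eps$ may depend on $n$, we also obtain a polynomial bound on the number of extra colors.

\begin{corollary}
For every $\delta>0$ there is $\gamma>0$ such that $\lceil\D+\D^{1-\gamma}\rceil$ colors suffice with high probability when $\D\ge n^{1/2+\delta}$ and the adversary is oblivious, and when $\D\ge n^{2/3+\delta}$ and the adversary is adaptive.
\end{corollary}

Neither exponent can be lowered.

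\begin{theorem}\label{thm:sharp}
For every $\delta>0$ there is $\eps>0$ such that the following holds for all large $\D$ and all $K\le(1+\eps)\D$. The process can be made to fail with probability at least $1-1/\D$, on a bipartite graph of maximum degree at most $\D$,
\begin{enumerate}[(a)]
\item by an oblivious adversary using at most $\D^{2+\delta}$ vertices, and
\item by an adaptive adversary using at most $\D^{3/2+\delta}$ vertices.
\end{enumerate}
\end{theorem}

Thus, on the scale of powers of $n$, the statement of Conjecture \ref{conj} is true above $\D=n^{1/2}$ and false below it. For its adaptive version the dividing line is $\D=n^{2/3}$.

\subsection{Connections to other results}

Blikstad, Svensson, Vintan and Wajc showed that other online algorithms use $(1+o(1))\D$ colors whenever $\D=\omega(\log n)$, first with randomness \cite{BSVW24} and then without it \cite{BSVW25}. Those algorithms keep and update a weight for each pair of a potential edge and a color. For the coloring process itself, \cite{BSVW25} proves failure when $\D=O(\log n)$, and reports experiments in which an adaptive adversary amplifies small biases between colors. An earlier analysis of error propagation along trees, for a related algorithm, is due to Kulkarni, Liu, Sah, Sawhney and Tarnawski \cite{KLSST}.

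Our analysis, especially in Section \ref{sec:lower}, is similar in spirit to the treatment of the random greedy matching process by Bal and Bennett \cite{BB}. They reveal the random structure only as it is needed, apply the differential equations method \cite{Wor}, and reduce the resulting large system to a few functions. The coloring process is a family of $K$ competing matching processes, and we reduce its $nK$ equations to one function per vertex. The main difficulty is stability: a Gr\"onwall estimate allows errors to grow exponentially in $n/\D$. We show instead that an error moves like a signed particle on a short random walk. This is a linearized form of the familiar fact that deleting a vertex changes a greedy matching along a single alternating path. We also use the classical dyadic decomposition of Rademacher and Menshov, and a union bound over sets of colors (Claim \ref{clm:op}) that is close in spirit to one in \cite{DGS}.

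Section \ref{sec:setup} derives the equations and the random walk representation. Section \ref{sec:conc} proves Theorems \ref{thm:obl} and \ref{thm:ada}, and Section \ref{sec:lower} proves Theorem \ref{thm:sharp}.

\section{Setting up the analysis for the process}\label{sec:setup}

With $2\D$ colors the process cannot fail, so we assume $(1+\eps)\D\le K<2\D$. Let $L=\eps^{-1}\log n$. In Sections \ref{sec:setup} and \ref{sec:conc}, both $A\lesssim B$ and $A=\tO(B)$ mean $|A|\le L^{O(1)}B$. The hidden exponent is absolute, and does not depend on $C$ or on the constant $C_1$ chosen later.

For $f,g\in\mathbb R^K$ we put $\ip fg=\frac1K\sum_cf_cg_c$ and $\|f\|=\ip ff^{1/2}$. Products of vectors are taken coordinatewise. We write $|\cdot|_2$ and $|\cdot|_\infty$ for the usual unnormalized norms.

\subsection{The trajectory}

Let $x_{v,c}(t)$ be the indicator that $c$ is free at $v$ after $t$ edges. For any evolving quantity $X$, we write $X(e)$ and $X(e^+)$ for its values just before and just after $e$ is colored. Quantities in a one-step formula are evaluated just before the step, and expectations there are conditional on the past.

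Let $p_v=1-\deg(v)/K\ge\eps/2$ be the current proportion of free colors at $v$. For $e=uv$ let $Z_e=\sum_cx_{u,c}x_{v,c}$, and let $\chi_e$ be the indicator vector of the color given to $e$. Then $\E\chi_e=x_ux_v/Z_e$. This suggests comparing all $K$ coordinates of $x_v$ with a single function $\lambda_v$, which changes only at edges at $v$ and satisfies
\begin{equation}\label{eq:traj}
\lambda_v(0)=1,\qquad \lambda_v(e^+)=\lambda_v(e)\big(1-r_e\lambda_u(e)\big)\quad\text{for }e=uv.
\end{equation}
We use two choices of the rates $r_e$.
\begin{itemize}
\item[(O)] For an oblivious adversary, $r_e=1/(Kp_up_v)$. Then $\lambda_v=p_v$ is deterministic.
\item[(A)] For an adaptive adversary, $r_e=1/Z_e$.
\end{itemize}
We \textbf{stop} the process, freezing all random variables, just before coloring the first edge $e=uv$ with $Z_e<\eps^2K/100$ or $\min(\lambda_u,\lambda_v)<\eps/10$. Our goal is to show that it is never stopped. In the stopped process $r_e\lesssim1/K$ and $\eps/20\le\lambda_v\le1$.

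Put
\[
y_v=\frac{x_v}{\lambda_v},\qquad a_v=y_v-1,\qquad \kappa_{v,e}=\frac{r_e\lambda_u}{1-r_e\lambda_u}\lesssim\frac1K,\qquad \omega_e=\frac1{r_eZ_e}\lesssim1 .
\]
Since $\E\,y_v(e^+)=y_v(1-x_u/Z_e)/(1-r_e\lambda_u)$, we have
\begin{equation}\label{eq:drift}
\E[a_v(e^+)-a_v(e)]=\kappa_{v,e}\,y_v(1-\omega_ey_u).
\end{equation}
In case (A) we have $\omega_e=1$. In case (O) the coordinates of $a_v$ sum to zero, so
\begin{equation}\label{eq:W}
Z_e=Kp_up_v(1+W_e),\qquad\omega_e=\frac1{1+W_e},\qquad\text{where }W_e=W_{uv}=\ip{a_u}{a_v}.
\end{equation}

For a nonempty set $I$ of at most four colors let $a_{v,I}=\prod_{c\in I}a_{v,c}$. Write $a_{v,I}=m_{v,I}+b_{v,I}$, where $b_{v,I}$ is the sum of the expected one-step changes and $m_{v,I}$ is a martingale. Both start at $0$. The single colors give vectors $m_v$ and $b_v$, and
\begin{equation}\label{eq:dm}
m_v(e^+)-m_v(e)=-(\chi_e-\E\chi_e)/\lambda_v(e^+).
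\end{equation}

At an edge at $v$, the variable $a_{v,I}$ changes by $\tO(1/K)$ unless the edge receives a color in $I$. That has conditional probability $\tO(1/K)$ and happens at most $|I|$ times. Hence $a_{v,I}$, $m_{v,I}$ and $b_{v,I}$ all have supremum and total variation $\tO(1)$, and each increment of $m_{v,I}$ has conditional variance $\tO(1/K)$.

\subsection{Dyadic intervals}

In this subsection and the next, the graph is the whole given graph in case (O), and the graph of the edges colored before stopping in case (A). An \textbf{incidence} is a pair $(w,f)$ with $w$ an end of the edge $f$, and $w'$ then denotes the other end. There are at most $nK$ incidences.

Number the edges at $v$ in order of arrival. Let $\cD_v$ be the family of intervals $\{i2^j+1,\dots,(i+1)2^j\}$ of such edges. Each edge lies in $O(\log n)$ members of $\cD_v$, and each interval of edges at $v$ is a disjoint union of $O(\log n)$ members. So if $\varphi$ has supremum and total variation $\tO(1)$, summation by parts gives, for any interval $J$ and any reals $X_e$,
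\begin{equation}\label{eq:abel}
\Big(\sum_{e\in J}\varphi(e)X_e\Big)^2\lesssim\sum_{J'\in\cD_v,\ J'\subseteq J}\Big(\sum_{e\in J'}X_e\Big)^2 .
\end{equation}

For $J\in\cD_w$, let $J^+$ be the set of edges $f$ at $w$ such that $J$ occurs in the binary decomposition of the set of edges at $w$ preceding $f$. Each $f$ lies in $O(\log n)$ of the sets $J^+$. Suppose $B_w$ starts at $0$ and changes only at edges at $w$, and write $B_w(J)$ for its increment over $J$. Then $B_w(f)=\sum_{J:f\in J^+}B_w(J)$, so by Cauchy--Schwarz
\begin{equation}\label{eq:split}
\Big(\sum_{(w,f)}B_w(f)X_{w,f}\Big)^2\le\Big(\sum_w\sum_{J\in\cD_w}B_w(J)^2\Big)\sum_w\sum_{J\in\cD_w}\Big(\sum_{f\in J^+}X_{w,f}\Big)^2 .
\end{equation}
The first factor may be restricted to intervals that end before the last edge with $X_{w,f}\ne0$.

\subsection{How errors propagate}

A \textbf{test} is a pair $\tau=(v,J)$ with $J\in\cD_v$.

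\begin{lemma}\label{lem:walk}
Let $\iota\in\{0,1\}$. Suppose the reals $\xi_w$ start at $0$, change only at edges at $w$, and satisfy
\[
\xi_w(f^+)=\xi_w(f)-\iota\kappa_{w,f}\xi_{w'}(f)+s_{w,f}.
\]
Then for every test $\tau=(v,J)$,
\[
\sum_{e=uv\in J}\kappa_{v,e}\xi_u(e)=\sum_{(w,f)}H^\iota_\tau(w,f)s_{w,f}.
\]
The coefficients depend only on the ordered graph and the rates, and vanish unless $f$ precedes the last edge of $J$. Moreover $H_\tau=|H^0_\tau|+|H^1_\tau|$ satisfies, for every $v$ and $(w,f)$,
\begin{equation}\label{eq:H}
\sum_{J\in\cD_v}H_{v,J}(w,f)\lesssim\frac1K,\qquad\sum_\tau H_\tau(w,f)\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
The coefficients exist by linearity, so only \eqref{eq:H} needs proof. Let $\iota=1$ and $q_w=\lambda_w\xi_w$. By \eqref{eq:traj},
\[
q_w(f^+)=(1-r_f\lambda_{w'})q_w-r_f\lambda_wq_{w'}+\lambda_w(f^+)s_{w,f}.
\]
Consider a particle which, if it is at $w$ when $f=ww'$ arrives, crosses $f$ with probability $r_f\lambda_{w'}$. Up to signs, its transition probabilities are the coefficients above. Start the particle at $w$ just after $f$. Then
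\[
|H^1_{v,J}(w,f)|\lesssim\frac1K\sum_{e=uv\in J}\mathbb P(\text{the particle is at $u$ just before $e$}).
\]
By \eqref{eq:traj}, a particle at $u$ at time $t$ never moves again with probability $\lambda_u(\text{end})/\lambda_u(t)\ge\eps/20$. It therefore visits at most $20/\eps$ vertices in expectation. Since the graph is simple, each visited vertex $u$ contributes at most one edge for a given $v$, and at most $\D$ edges over all $v$. This gives \eqref{eq:H}. For $\iota=0$ use a particle that never moves.
\end{proof}

Given a vector $\sigma$ indexed by the vertices, define
\[
h_\tau^2=\frac1K\sum_{(w,f)}H_\tau(w,f)^2,\qquad R_\tau=\frac1K\sum_{(w,f)}H_\tau(w,f)(\sigma_w^2+\sigma_{w'}^2).
\]
It follows from \eqref{eq:H} that for every $v$,
\begin{equation}\label{eq:hR}
\sum_{J}h_{v,J}^2\lesssim\frac n{K^2},\qquad\sum_\tau h_\tau^2\lesssim\frac nK,\qquad
\sum_JR_{v,J}\lesssim\frac{|\sigma|_2^2}K,\qquad\sum_\tau R_\tau\lesssim|\sigma|_2^2 .
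\end{equation}

\section{Dynamic concentration and proofs of success}\label{sec:conc}

We use Freedman's inequality \cite{Fre} and its matrix form, due to Tropp \cite{Tro}.

\begin{theorem}[Freedman, Tropp]\label{thm:fre}
Let $X_1,X_2,\dots$ be martingale differences that are real $d_1\times d_2$ matrices of operator norm at most $R$. Suppose that $\sum_j\E[X_jX_j^T\mid\text{past}]$ and $\sum_j\E[X_j^TX_j\mid\text{past}]$ always have operator norm at most $V$. Then the probability that some partial sum has operator norm at least $t$ is at most $(d_1+d_2)\exp(-t^2/(2V+2Rt/3))$.
\end{theorem}

In the scalar case, all partial sums are $O(\sqrt{V\ell}+R\ell)$ with probability at least $1-2e^{-\ell}$. We say that an event holds \textbf{with very high probability} (w.v.h.p.) if it fails with probability $n^{-\omega(1)}$. We intersect polynomially many such events without further comment.

In both cases (O) and (A), w.v.h.p.
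\begin{equation}\label{eq:mm}
\ip{m_u}{m_v}\lesssim K^{-1/2}\quad\text{for all $u\neq v$, as long as the edge $uv$ has not been colored.}
\end{equation}
Indeed, until then $m_u$ and $m_v$ never change at the same step, so $\ip{m_u}{m_v}$ is a martingale. It changes at no more than $2\D$ steps, each time by $\tO(1/K)$, by \eqref{eq:dm}.

\subsection{Proof of Theorem \ref{thm:obl}}

We use the rates (O), so the coefficients $\kappa$ and $H$ are deterministic.

\begin{claim}\label{clm:mart}
Fix color sets $I,I'$ and deterministic reals $g_{w,f}$. Then w.v.h.p.
\begin{enumerate}[(i)]
\item $\sum_{(w,f)}g_{w,f}\big(m_{w,I}(f^+)-m_{w,I}(f)\big)\lesssim\big(\sum_w\max_fg_{w,f}^2\big)^{1/2}$;
\item $\sum_{(w,f)}g_{w,f}\,m_{w,I}(f)\,m_{w',I'}(f)\lesssim\big(\sum_{(w,f)}g_{w,f}^2\big)^{1/2}$.
\end{enumerate}
In particular, for fixed reals $g_w$ and fixed times $t_w$, w.v.h.p.\ $\sum_wg_wm_{w,I}(t_w)\lesssim|g|_2$.
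\end{claim}

\begin{proof}
Part (i) is Theorem \ref{thm:fre}, since a step involves two vertices and each vertex is involved in at most $\D$ steps, each with variance $\tO(1/K)$. The last sentence of the claim is a special case.

For (ii), let the term indexed by $(w,f)$ evolve in time and freeze it just before $f$. No earlier edge contains both $w$ and $w'$, so the sum is a martingale. Its increment at an edge $e$ is a sum of at most four terms. Each is the increment of $m_{u,I}$ or $m_{u,I'}$ for some $u\in e$, multiplied by a predictable coefficient. That coefficient is a fixed linear combination of martingales at distinct neighbors of $u$. By (i), w.v.h.p.\ it is $\tO(G_u)$, where $G_u^2$ is the sum of $g_{w,f}^2$ over incidences with $u\in f$. Replace the coefficient by $0$ whenever it exceeds this bound, and apply Theorem \ref{thm:fre} with $V,R^2\lesssim\sum_uG_u^2$.
\end{proof}

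\begin{proof}[Proof of Theorem \ref{thm:obl}]
We first expand the drift of $a_{v,I}$ at $e=uv$, for $|I|\le3$. An edge receives only one color, so a product of the increments of two or more distinct coordinates of $a_v$ has expectation $\tO(K^{-2})$. By \eqref{eq:drift} the drift is therefore
\[
\kappa_{v,e}\sum_{c\in I}(a_{v,I}+a_{v,I\setminus c})(1-\omega_ey_{u,c})+\tO(K^{-2}),
\]
where $a_{v,\emptyset}=1$. By \eqref{eq:W},
\[
1-\omega_ey_{u,c}=-a_{u,c}+\frac1K\sum_{c'\notin I}a_{v,c'}a_{u,c'}(1+a_{u,c})+\tO(W_e^2+1/K).
\]
Multiplying out gives
\begin{equation}\label{eq:expand}
b_{v,I}(e^+)-b_{v,I}(e)=\kappa_{v,e}\Big(-\mathbf 1_{|I|=1}\,a_{u,I}+\sum_{I',I''}\alpha^I_{I',I''}\,a_{v,I'}a_{u,I''}+\tO(W_e^2+1/K)\Big).
\end{equation}
Here $1\le|I'|\le|I|+1$ and $1\le|I''|\le2$. The coefficients $\alpha^I_{I',I''}$ are constants, and their absolute values have sum $O(1)$.

We track
\[
\sigma_v(t)^2=\frac1K+\sum_{J}\ \max_{|I|\le3}b_{v,I}(J)^2,
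\]
where the sum is over the $J\in\cD_v$ whose edges have all been colored by time $t$. Then $b_{v,I}(t)\lesssim\sigma_v(t)$ for $|I|\le3$. Together with \eqref{eq:mm} this gives
\begin{equation}\label{eq:Wsig}
W_e\lesssim\sigma_u(e)+\sigma_v(e).
\end{equation}

Suppose the process has colored $t$ edges without being stopped, and write $\sigma=\sigma(t-1)$. For a test $\tau=(v,J)$ completed by time $t$, let $A_{\tau,I}=\sum_{e=uv\in J}\kappa_{v,e}a_{u,I}(e)$. Apply \eqref{eq:abel} to \eqref{eq:expand}, with $\varphi=1$ or $\varphi=a_{v,I'}$, and use \eqref{eq:Wsig} for the error term. We get
\begin{equation}\label{eq:sigA}
\sigma_v(t)^2\lesssim\frac1K+\sum_J\max_{|I|\le2}A_{v,J,I}^2+E_v^2,\qquad E_v=\frac1K\sum_{u\sim v}(\sigma_u^2+\sigma_v^2).
\end{equation}

Fix $|I|\le2$ and split $a_{u,I}=m_{u,I}+b_{u,I}$ in $A_{\tau,I}$. The martingale part is $\tO(\sqrt{|J|}/K)$ by Claim \ref{clm:mart}. To the other part we apply Lemma \ref{lem:walk} with $\xi_w=b_{w,I}$ and $\iota=\mathbf 1_{|I|=1}$. By \eqref{eq:expand} and \eqref{eq:Wsig},
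\[
s_{w,f}=\kappa_{w,f}\Big(-\iota\, m_{w',I}+\sum_{I',I''}\alpha^I_{I',I''}(m_{w,I'}+b_{w,I'})(m_{w',I''}+b_{w',I''})+\tO(\sigma_w^2+\sigma_{w'}^2)\Big).
\]
Put $g_{w,f}=H^\iota_\tau(w,f)\kappa_{w,f}$, so that $\sum g_{w,f}^2\lesssim h_\tau^2/K$. There are four kinds of contribution to $\sum H^\iota_\tau s$.
\begin{itemize}
\item In the linear term, an increment of $m_{u,I}$ has a coefficient of size at most $\sum_{f=wu}|g_{w,f}|$. The squares of these bounds sum to $\tO(h_\tau^2)$ by Cauchy--Schwarz. So this term is $\tO(h_\tau)$ by Claim \ref{clm:mart}(i).
\item The products of two martingales contribute $\tO(h_\tau/\sqrt K)$, by Claim \ref{clm:mart}(ii).
\item For a product of a $b$ and an $m$, apply \eqref{eq:split} at the end carrying $b$. Each inner sum over $J^+$ is a fixed combination of martingales at distinct vertices, so Claim \ref{clm:mart} bounds it. The contribution is $\tO(|\sigma|_2h_\tau/\sqrt K)$.
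\item The products of two $b$'s and the error term contribute $\tO(R_\tau)$.
\end{itemize}
Only polynomially many instances of Claim \ref{clm:mart} were used, all with deterministic coefficients. We assume that they all hold, along with \eqref{eq:mm}.

Let $B_v=E_v+\sum_JR_{v,J}$. Substituting in \eqref{eq:sigA} gives
\begin{equation}\label{eq:closed}
\sigma_v(t)^2\lesssim\frac1K+\Big(1+\frac{|\sigma|_2^2}K\Big)\sum_Jh_{v,J}^2+B_v^2 .
\end{equation}
By \eqref{eq:hR}, we have $\max_vB_v\lesssim|\sigma|_2^2/K+|\sigma|_\infty^2$ and $\sum_vB_v\lesssim|\sigma|_2^2$.

Let $\zeta=\sqrt n/K$, so that $(2K)^{-1/2}\le\zeta\le L^{-C}$. Let $\Lambda=L^{C_1}$, with $C\ge2C_1$. We show by induction that
\[
|\sigma(t)|_\infty\le\Lambda\zeta,\qquad|\sigma(t)|_2^2\le\Lambda^2\zeta^2K .
\]
This holds at $t=0$. If it holds at $t-1$, then
\[
|\sigma|_2^2/K\le1,\qquad\max_vB_v\lesssim\Lambda^2\zeta^2\le\zeta,\qquad\sum_vB_v^2\lesssim\Lambda^4\zeta^4K\le\zeta^2K.
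\]
Now \eqref{eq:closed} and \eqref{eq:hR} give $|\sigma(t)|_\infty\lesssim\zeta$ and $|\sigma(t)|_2^2\lesssim\zeta^2K$. A large enough $C_1$ absorbs the hidden factors and completes the induction.

Finally, for $C$ large, \eqref{eq:Wsig} shows that the next edge always has $|W_e|\le1/2$. Hence $Z_e\ge\eps^2K/8$, and the process is never stopped.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ada}}

We now use the rates (A). An adaptive adversary can bias any single color, so we work with estimates that are averaged over the colors but hold for all coefficients at once. Let $m_u[j]$ be the value of $m_u$ after the first $j$ edges at $u$, or its final value if there are fewer.

\begin{claim}\label{clm:op}
W.v.h.p., for all sets $S$ of at most $K$ vertices, all $j_u\in\{0,\dots,\D\}$ and all reals $g_u$,
\[
\Big\|\sum_{u\in S}g_um_u[j_u]\Big\|\lesssim|g|_2 .
\]
\end{claim}

\begin{proof}
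Fix $S$, the $j_u$, and a set $T$ of colors, with $S$ and $T$ nonempty. By \eqref{eq:dm}, $\sum_{u\in S}\sum_{c\in T}m_{u,c}[j_u]$ is the final value of a martingale with increments $\tO(1)$ and total variance $\tO(|S||T|)$. Apply Theorem \ref{thm:fre} with $\ell=(|S|+|T|)\log^2n$. This allows a union bound over all choices, and shows that the sum is always $\tO(\sqrt{|S||T|K})$.

Now take $g$ and a vector $z\in\mathbb R^K$, split them into positive and negative parts, and write each part as an integral of the indicators of its level sets. For a nonnegative vector with entries $g_1\ge g_2\ge\cdots$ we have
\[
\int_0^\infty|\{i:g_i>t\}|^{1/2}\,dt=\sum_i(\sqrt i-\sqrt{i-1})g_i\lesssim|g|_2 .
\]
Hence $\sum_{u,c}g_uz_cm_{u,c}[j_u]\lesssim\sqrt K|g|_2|z|_2$ for all $z$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ada}]
Fix an outcome satisfying Claim \ref{clm:op} and \eqref{eq:mm}. The rest of the argument is deterministic. The coefficients $\kappa$ and $H$ depend on the outcome but not on the color.

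Fix a color and omit it from the notation. Let $\sigma_v(t)^2=\sum_Jb_v(J)^2$, summed over the $J\in\cD_v$ completed by time $t$. By \eqref{eq:drift} the increment of $b_w$ at $f$ is
\[
-\kappa_{w,f}y_wa_{w'}=-\kappa_{w,f}b_{w'}+s_{w,f},\qquad s_{w,f}=-\kappa_{w,f}(y_wm_{w'}+m_wb_{w'}+b_wb_{w'}).
\]
So \eqref{eq:abel} gives
\begin{equation}\label{eq:adasig}
\sigma_v(t)^2\lesssim\Phi_v^2+\sum_J\Big(\sum_{e=uv\in J}\kappa_{v,e}b_u(e)\Big)^2,\qquad
\Phi_v^2=\sum_{J\in\cD_v}\Big(\sum_{e=uv\in J}\kappa_{v,e}m_u(e)\Big)^2,
\end{equation}
where the first sum over $J$ is over completed intervals.

For a test $\tau$ put $g_{w,f}=H^1_\tau(w,f)\kappa_{w,f}$, and define
\[
Y_\tau=\sum_w\Big(\sum_{J\in\cD_w}\Big(\sum_{f\in J}g_{w,f}m_{w'}(f)\Big)^2\Big)^{1/2},\qquad
\Psi_\tau^2=\sum_w\sum_{J\in\cD_w}\Big(\sum_{f\in J^+}g_{w',f}m_{w'}(f)\Big)^2 .
\]
Write $\sigma=\sigma(t-1)$. By Lemma \ref{lem:walk}, the term indexed by $\tau=(v,J)$ in \eqref{eq:adasig} is the square of $\sum H^1_\tau s$. The three parts of $s$ contribute $\tO(Y_\tau)$ to this sum by \eqref{eq:abel}, at most $\Psi_\tau|\sigma|_2$ by \eqref{eq:split}, and $\tO(R_\tau)$, respectively. Let $Y^2=\sum_v\Phi_v^2+\sum_\tau Y_\tau^2$ and $\Psi^2=\sum_\tau\Psi_\tau^2$. Summing over $v$ and using \eqref{eq:hR}, we get
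\begin{equation}\label{eq:adaclosed}
|\sigma(t)|_2\lesssim Y+\Psi|\sigma|_2+|\sigma|_2^2/\sqrt K .
\end{equation}

Next regard $\Phi_v,Y_\tau,\Psi_\tau,Y,\Psi$ as vectors indexed by the colors. Each inner sum in their definitions runs over distinct neighbors of one vertex, so Claim \ref{clm:op} applies. It gives
\[
\|\Phi_v\|^2\lesssim\frac1K,\qquad\|Y_\tau\|\lesssim\sum_w\Big(\sum_fg_{w,f}^2\Big)^{1/2}\lesssim\sqrt{\frac nK}\,h_\tau,\qquad\|\Psi_\tau\|^2\lesssim\frac{h_\tau^2}K .
\]
By \eqref{eq:hR}, $\|Y\|^2\lesssim n^2/K^2$ and $\|\Psi\|^2\lesssim n/K^2$.

Let $\Lambda=L^{C_1}$, and call a color \textbf{good} if $Y\le\sqrt K/\Lambda^2$ and $\Psi\le1/\Lambda$ for that color. By Markov's inequality the proportion of other colors is $\tO(\Lambda^4n^2/K^3)$. This is at most $\Lambda^{-2}$ when $C$ is large compared with $C_1$.

For a good color and large $C_1$, induction using \eqref{eq:adaclosed} shows that $|\sigma(t)|_2\le\sqrt K/\Lambda$ at all times. Then \eqref{eq:adasig} gives
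\[
b_v\lesssim\sigma_v\lesssim\Phi_v+\frac1K\sum_{u\sim v}\sigma_u\lesssim\Phi_v+\frac1\Lambda .
\]
For the other colors $b_v\lesssim1$. Hence $\|b_v\|\lesssim1/\Lambda$ for all vertices at all times.

Suppose the process is stopped at $e=uv$. By \eqref{eq:dm} the coordinates of $m_u$ and of $m_v$ sum to zero. Using \eqref{eq:mm} as well, we find
\[
\frac{p_v}{\lambda_v}=\ip{y_v}1=1+\tO(1/\Lambda),\qquad\frac{Z_e}{K\lambda_u\lambda_v}=\ip{y_u}{y_v}=1+\tO(1/\Lambda),
\]
and likewise for $p_u/\lambda_u$. For large $C_1$ this gives $\lambda_u,\lambda_v\ge\eps/4$ and $Z_e\ge\eps^2K/32$, contradicting the stopping rule.
\end{proof}

\section{Lower bounds on the density}\label{sec:lower}

In this section we prove Theorem \ref{thm:sharp}. When an edge between two sets of vertices receives color $c$, each set loses one free copy of $c$. So a set that uses up almost all its colors passes its imbalance between colors to its neighbors. We merge imbalances along a binary tree. Independent imbalances grow by a factor of almost $\sqrt2$ per level, and aligned ones by a factor of almost $2$.

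We may assume $\delta\le1/10$, and also $K\ge\D$, since otherwise a star suffices. Let $\eta>0$ be a small constant, let $\eps\le\eta$, and put
\[
d=\Big\lfloor\frac{(1-\eta)K}3\Big\rfloor,\qquad N=\lceil K^{1+\delta/20}\rceil,\qquad\nu=\frac{\log K}{\sqrt K},\qquad\nu'=\frac{\nu K}N .
\]
Note that $3d\le\D$ and $\nu'=o(N^{-1/2})$. Asymptotics are now as $K\to\infty$, and implied constants may depend on $\delta$ and $\eta$ but not on $\eps$. We use the notation of case (O), so $a_v=x_v/p_v-1$. Besides Theorem \ref{thm:fre} we use Hoeffding's inequality \cite{Hoe}, both for independent variables and for sampling without replacement.

\subsection{One merging step}

A \textbf{block} $U$ is a set of $N$ vertices of equal current degree, identified with $\mathbb Z_N$. Let $p_U$ be the common value of $p_u$, and put
\[
F_U=Kp_U,\qquad q_U=\avg_{u\in U}(x_u-p_U)\in\mathbb R^K .
\]
Let $s_U$ be the operator norm of the matrix with rows $a_u$, $u\in U$, divided by $\sqrt{NK}$. Thus
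\begin{equation}\label{eq:op}
\Big\|\sum_{u\in U}g_ua_u\Big\|\le s_U\sqrt N\,|g|_2\quad\text{for all }g,\qquad\text{and so }\|q_U\|\le s_U .
\end{equation}

Let $U_1,U_2$ be blocks, both of degree $0$ or both of degree $2d$, and let $V$ be a new block of degree $0$. We \textbf{merge} $U_1$ and $U_2$ into $V$ in two phases. Phase $i$ has $d$ rounds. In each round we choose a shift $j\in\mathbb Z_N$ uniformly among those not yet used in this phase, and present the perfect matching that joins each $v\in V$ to $v+j\in U_i$. All degrees remain at most $3d$, so $p_v\ge\eta$ throughout.

\begin{lemma}\label{lem:merge}
There are numbers $\theta_1,\theta_2=1+O(\eta\log(1/\eta))$, with an absolute implied constant, and a constant $\delta_0>0$ with the following property. Fix the states of $U_1$ and $U_2$ before the merge. Put $q_i=q_{U_i}$ and $Q_c=|q_{1,c}|+|q_{2,c}|$, and suppose $S=\nu+s_{U_1}+s_{U_2}\le\delta_0$. Then there is an event of probability at least $1-K^{-100}$ on which every edge of the merge is colored, and afterwards, for every $c$,
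\begin{enumerate}[(i)]
\item $q_{V,c}=-\theta_1q_{1,c}-\theta_2q_{2,c}+M_c+O(Q_c^2+S^2+\nu')$;
\item $|q_{V,c}|\le Q_c+O(\nu+S^2)$;
\item $s_V\le O(\|Q\|+\nu)+S/10$.
\end{enumerate}
Here the $M_c$ are random variables with $\E M_c=0$ and $\E M_c^4=O(\nu^4)$. If the $U_i$ have degree $0$, then $\E\|M\|^2=\Omega(1/N)$. The definition of the event treats all colors alike.
\end{lemma}

\begin{proof}
Write $U$ for the block of the current phase, and reveal each shift at the start of its round. Call $(u,v)\in U\times V$ \textbf{available} if $uv$ is not yet an edge. The partner of a vertex in the next round is uniform among its at least $N-d$ available partners. We freeze everything at the start of a round if some available pair has $|W_{uv}|>1/2$.

In a round, the change in $a_v$ has three parts: the martingale increment \eqref{eq:dm}, the average $D_v$ of the drift \eqref{eq:drift} over the available partners, and the difference between the actual drift and $D_v$. We call the last part the shift noise. The same applies to $u\in U$. Here $m_u$ and $m_v$ are counted from the start of the merge, and $a_u^0$ denotes the initial value of $a_u$. Let $X_c$ be the proportion of the edges of a round that receive color $c$, and let $\xi_c$ be $X_c$ minus its expectation at the start of the round.

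\emph{The good event.} With probability $1-e^{-\Omega(\log^2K)}$ the following hold throughout.
\begin{enumerate}[(1)]
\item Every nontrivial character of $\mathbb Z_N$ has sum at most $\sqrt K\log K$ in absolute value over the shifts used so far in the phase.
\item On each block, the matrix with rows $m_v$ has operator norm at most $\nu\sqrt{NK}$.
\item Every coordinate of the accumulated shift noise at every vertex is at most $\nu$ in absolute value.
\item $|\ip{a_u^0+m_u}{m_v}|\le\nu$ for every available pair.
\item Every sum of $\xi_c$ over an interval of rounds is at most $\nu$ in absolute value.
\end{enumerate}
Item (1) is Hoeffding's inequality. For (2), the differences in Theorem \ref{thm:fre} have a single nonzero row and norm $O(1)$. The covariance matrix of $\chi_e$ has norm $O(1/K)$, so the two variance sums have norms $O(K)$ and $O(N)$. In (3) and (4) there are $O(K)$ increments of size $O(1/K)$, as in \eqref{eq:mm}. In (5), the shift contributes an increment $O(1/K)$ per round, and the color choices contribute increments at most $1/N$ with total variance $O(1/N)$.

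By Fourier expansion, (1) implies that for bounded functions $f$ on $U$ and $g$ on $V$,
\begin{equation}\label{eq:mix}
\avg_{(u,v)\text{ available}}f(u)g(v)=\avg_Uf\cdot\avg_Vg+O(\nu').
\end{equation}

\emph{Single vertices.} Let $\rho$ be $\nu$ plus the largest value so far, over all vertices, of the norm of the accumulated sum of the $D$'s. Put $\bar S=S+\rho$. The operator norm is at most the Frobenius norm, so (2)--(4) give
\[
s_U=O(\bar S),\qquad s_V=O(\rho),\qquad W_{uv}=O(\rho)\ \text{ for available pairs}.
\]
Averaging over the available partners $u$ of $v$, we have
\[
D_v=\frac{y_v}{F_V-1}\avg_u\big(-a_u+W_{uv}+W_{uv}a_u+O(W_{uv}^2)\big).
\]
By \eqref{eq:op}, $\avg_ua_u$ differs from $q_U/p_U$ by at most $s_U\sqrt{2d/N}=o(\bar S)$ in norm, and $\|\avg_uW_{uv}a_u\|=O(\bar S^2)$. Also $\avg_uW_{uv}=\ip{\avg_ua_u}{a_v}$. Hence
\begin{equation}\label{eq:D}
K\|D_v\|=O(\|q_U\|+\bar S^2)+o(\bar S),
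\end{equation}
and the same holds for $u\in U$ with $q_V$ in place of $q_U$.

\emph{Block averages.} The expectation of $KX_c$ is the average of $y_{u,c}y_{v,c}(1-W_{uv}+O(W_{uv}^2))$ over available pairs. Expand $W_{uv}$ as an average over colors and apply \eqref{eq:mix} to each term. With \eqref{eq:op} this gives
\[
\avg_{\text{available}}y_{u,c}y_{v,c}W_{uv}=\Big\langle\avg_Uy_{u,c}a_u,\ \avg_Vy_{v,c}a_v\Big\rangle+O(\nu')=O(\bar S^2+\nu').
\]
Fix $c$ and omit it. Put $\bar y=1+q_U/p_U\in[0,1/\eta]$. In one round $q_U$ and $q_V$ both change by $1/K-X$, which by \eqref{eq:mix} equals
\begin{equation}\label{eq:ode}
-\frac{q_U}{F_U}-\frac{\bar y\,q_V}{F_V}-\xi+O\Big(\frac{\bar S^2+\nu'}K\Big).
\end{equation}
For $\alpha,\beta\in[0,1]$, subtracting $\alpha q_U+\beta q_V$ from both $q_U$ and $q_V$ does not increase $|q_U|+|q_V|$. Apply this after adding the accumulated sum of the $\xi$'s to both variables. By (5), that substitution removes $\xi$ from \eqref{eq:ode} at a cost of $O(\nu/K)$ per round. It follows that at all times
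\begin{equation}\label{eq:l1}
|q_{U,c}|+|q_{V,c}|\le Q_c+O(\nu+\bar S^2).
\end{equation}

By \eqref{eq:D} and \eqref{eq:l1}, at the end of each round
\[
\rho=O(\|Q\|+\nu+\bar S^2)+o(\bar S),
\]
where $\bar S$ is taken at the start of that round. Since $\|Q\|\le S\le\delta_0$, induction on the rounds gives $\bar S=O(S)$ if $\delta_0$ is small. So the merge is never frozen, and (ii) and (iii) follow.

\emph{The linear part.} By \eqref{eq:l1}, replacing $\bar y$ by $1$ in \eqref{eq:ode} costs $O((Q_c^2+S^2)/K)$. The resulting linear recursion has deterministic coefficients and does not increase $|q_U|+|q_V|$. This gives (i), where $M_c$ is a sum of the $\xi_c$ with deterministic weights of size at most $2$. As in (5), $|M_c|\le\nu$ with probability $1-e^{-\Omega(\log^2K)}$. Since $M_c=O(K)$ always, $\E M_c^4=O(\nu^4)$.

The values of the $\theta_i$ matter only when the $U_i$ have degree $2d$, since otherwise $q_i=0$. In the homogeneous linear recursion $q_V-q_U$ is constant during a phase, and $q_U$ is replaced in each round by
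\begin{equation}\label{eq:hom}
\Big(1-\frac1{F_U}-\frac1{F_V}\Big)q_U-\frac{q_V-q_U}{F_V}.
\end{equation}
Here $F_V\ge K/3$, while $F_U$ falls from at least $K/3$ to $F_*=K-3d\le\eta K+3$. So the final value of $|q_U|$ is at most
\[
\frac{3F_*}K|q_U|+\frac3K\sum_{F=F_*}^K\frac{F_*}F\,|q_V-q_U|=O(\eta\log(1/\eta))(|q_U|+|q_V|),
\]
in terms of the values at the start of the phase. Thus each phase replaces $q_V$ by $q_V-q_U$, up to a linear error with coefficients $O(\eta\log(1/\eta))$. This gives the estimate for the $\theta_i$.

Finally, $\xi$ does not affect $q_V-q_U$. So by \eqref{eq:hom}, every round of the second phase has weight $\Omega(1)$ in $M$, in absolute value. Given the shift, the $N$ edges of an unfrozen round are colored independently, and each color has probability $O(1/K)$. Hence the conditional variances of the $X_c$ sum to at least $1/(2N)$. Summing over $d$ rounds gives $\E\|M\|^2=\Omega(1/N)$.
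\end{proof}

\subsection{The first level}

Fix $z\in\{\pm1\}^K$ with $\lfloor K/2\rfloor$ positive entries. We define random blocks of levels $1,2,\dots$, some of which are declared \textbf{sound}. For such a block, let $\hat q$ and $\hat s$ equal $q$ and $s$ at the moment the block is completed if it is sound, and $0$ otherwise. For level $k$, let $\pi_k$ be the probability of not being sound, and put
\[
\alpha_k=(\E\|\hat q\|^2)^{1/2},\quad\beta_k=|\E\ip z{\hat q}|,\quad\varphi_k=\max_c(\E\hat q_c^4)^{1/4},\quad\psi_k=(\E\hat s^4)^{1/4}.
\]

\begin{claim}\label{clm:start}
An oblivious adversary can use $O(N)$ vertices to build a block of degree $2d$ with
\[
\pi_1\le K^{-90},\qquad\varphi_1,\psi_1=O(\nu),\qquad\alpha_1=\Omega(N^{-1/2}).
\]
An adaptive adversary can also ensure $\beta_1=\Omega(1/(\nu K))$. In both cases the law of $\hat q$ is invariant under the permutations of the colors that fix $z$.
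\end{claim}

\begin{proof}
The oblivious adversary merges two blocks of degree $0$. The result is sound if the event of Lemma \ref{lem:merge} holds. Here $Q=0$ and $S=\nu$, and $\nu^2+\nu'=o(N^{-1/2})$, so the lemma gives all the bounds.

The adaptive adversary builds two independent such blocks $V'$ and $V''$. For $i\in\mathbb Z_N$, let $f_i$ be the vector $x$ at the $i$th vertex of $V'$ minus the vector $x$ at the $i$th vertex of $V''$. Put $\Gamma_c=\avg_if_{i,c}f_i$. If both blocks are sound, then $\|\Gamma_c\|=O(\nu)$ by \eqref{eq:op}.

The joint law of the two blocks is invariant under all permutations of the colors. In estimating probabilities we may therefore treat $z$ as uniformly permuted. It is then a vector of independent signs conditioned on an event of probability at least $1/(K+1)$. By Hoeffding's inequality, with probability at least $1-K^{-95}$ both blocks are sound and
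\begin{equation}\label{eq:z}
|\ip{f_i}z|\le\nu\ \text{ for all }i,\qquad|\ip{\Gamma_c}z|\le\nu\|\Gamma_c\|\ \text{ for all }c.
\end{equation}

In that case the adversary forms a new block. Independently for each $i$, it takes the $i$th vertex of $V'$ with probability $\frac12(1+\ip{f_i}z/\nu)$, and the $i$th vertex of $V''$ otherwise. The new block has $s=O(\nu)$. The expectation of its $q_c$ over these choices is
\[
\frac{q_{V',c}+q_{V'',c}}2+\frac{\ip{\Gamma_c}z}{2\nu}=O(\nu).
\]
Declare it sound if every $q_c$ is within $\nu$ of this value. By Hoeffding's inequality this fails with probability less than $K^{-100}$. If $V'$ or $V''$ is unsound, or \eqref{eq:z} fails, the adversary just takes $V'$ and declares it unsound. This gives the bounds on $\pi_1$, $\varphi_1$ and $\psi_1$.

Conditional on $V'$ and $V''$ being sound, the two free sets that define $f_i$ are independent uniform subsets of $[K]$ of size $K-2d$. So $\ip{f_i}z$ has second moment $\Omega(1/K)$, while $q_{V'}$ and $q_{V''}$ have mean zero. Since $\avg_cz_c\ip{\Gamma_c}z=\avg_i\ip{f_i}z^2$, we obtain $\beta_1=\Omega(1/(\nu K))$. Finally $\alpha_1\ge\beta_1\ge N^{-1/2}$.
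\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $g=2^{1/(1+\delta/4)}$, so that $1.4^2<g<2$. Fix $g<g_1<g_2<2$. Choose $\eta$ so small that $\theta_1,\theta_2>0$ and that $\theta_1+\theta_2$ and $\theta_1^2+\theta_2^2$ are both at least $g_2$.

A block of level $k+1$ is obtained by merging two independent blocks of level $k$, built on disjoint sets of vertices. It is sound if both of them are sound, $S\le\delta_0$, and the event of Lemma \ref{lem:merge} holds. The construction uses $O(2^kN)$ vertices and is bipartite.

\emph{Fourth moments.} By the symmetry in Claim \ref{clm:start}, which passes to all levels, $\E\hat q_c^2\le4\alpha_k^2$ for every $c$. Independence then gives
\[
\E(|\hat q_{1,c}|+|\hat q_{2,c}|)^4\le2\varphi_k^4+16\varphi_k^3\alpha_k+96\alpha_k^4\le(1.2\varphi_k+4\alpha_k)^4 .
\]
So parts (ii) and (iii) of Lemma \ref{lem:merge} yield
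\[
\varphi_{k+1}\le1.2\varphi_k+4\alpha_k+O(\nu+\delta_0\psi_k),\qquad\psi_{k+1}\le O(\varphi_k+\nu)+\psi_k/5 .
\]
Choose a small constant $c_0$, and then decrease $\delta_0$ if necessary, so that $w_k=\varphi_k+c_0\psi_k$ satisfies the first inequality below. The second is Markov's inequality.
\begin{equation}\label{eq:w}
w_{k+1}\le1.25w_k+O(\alpha_k+\nu),\qquad\pi_{k+1}\le2\pi_k+O(w_k^4)+K^{-100}.
\end{equation}

\emph{First and second moments.} Let $T=-\theta_1\hat q_1-\theta_2\hat q_2+M$, where we set $M=0$ unless both inputs are sound and $S\le\delta_0$. The inputs are independent and identically distributed, so $\E\hat q_{1,c}\hat q_{2,c}\ge0$. Also $M$ has mean zero given the inputs. Hence
\[
\E\|T\|^2\ge g_2\alpha_k^2,\qquad|\E\ip zT|\ge g_2\beta_k .
\]
Compare $T$ with the new $\hat q$, using Lemma \ref{lem:merge}(i) on the sound event and H\"older's inequality off it. We find $(\E\|\hat q-T\|^2)^{1/2}\le e_k$, where
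\[
e_k=O\big((w_k+\nu)^2+\nu'+(w_k+\nu)\pi_{k+1}^{1/4}\big).
\]
Therefore
\begin{equation}\label{eq:growth}
\alpha_{k+1}\ge\sqrt{g_2}\,\alpha_k-e_k,\qquad\beta_{k+1}\ge g_2\beta_k-e_k .
\end{equation}

We claim that there is a constant $\delta_1>0$ such that, as long as $\alpha_1,\dots,\alpha_k\le\delta_1$,
\begin{equation}\label{eq:ind}
e_k=O(\alpha_k^2+1.25^{2k}\nu^2+\nu')\qquad\text{and}\qquad\alpha_{k+1}^2\ge g_1\alpha_k^2 .
\end{equation}
By induction, the $\alpha_j$ with $j\le k$ grow by a factor of at least $1.4$ per level. So \eqref{eq:w} gives $w_j=O(\alpha_j+1.25^j\nu)$ for $j\le k$. Since $1.25^4>2$, it also gives $\pi_{k+1}^{1/4}=O(\alpha_k+1.25^k\nu)$. This proves the bound on $e_k$, with a constant independent of $k$ and $\delta_1$.

Next, $\alpha_k=\Omega(1.4^kN^{-1/2})$ and $1.25^2<1.4^{3/2}$. Hence
\[
1.25^{2k}\nu^2=O\big(\nu^2(N^{1/2}\alpha_k)^{3/2}\big)=O(\nu^2N^{3/4}\alpha_k)=o(\alpha_k).
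\]
Also $\nu'=o(\alpha_k)$. So $e_k\le(O(\delta_1)+o(1))\alpha_k$, and for small $\delta_1$ the second part of \eqref{eq:ind} follows from \eqref{eq:growth}.

\emph{The number of levels.} Let $h$ be the first level with $\alpha_h>\delta_1$. In the oblivious construction, \eqref{eq:ind} gives $g^h=O(N)$. So we have used $O(2^hN)=O(N^{2+\delta/4})=O(K^{2+\delta/2})$ vertices.

In the adaptive construction put $P_k=\alpha_k^2+c_1\beta_k$, where $c_1$ is a small constant. By \eqref{eq:growth} and \eqref{eq:ind}, for $k<h$,
\[
P_{k+1}\ge\frac{g+g_1}2P_k-O(1.25^{2k}\nu^2+\nu').
\]
We have $P_1=\Omega(1/(\nu K))$, so $\nu^2$ and $\nu'$ are $o(P_1)$. Since $1.25^2<g$, induction gives $P_{k+1}\ge gP_k$ for $k<h$. As $P_k\le2$, we get $g^h=O(\nu K)=O(\sqrt K\log K)$. So we have used $O(2^hN)=O(K^{3/2+\delta/2})$ vertices.

\emph{Forcing failure.} Let $V$ be a block of level $h$, with $p=p_V=1-2d/K$ and $q=q_V$. Add $N^*=\lceil N(\D-2d)/\D\rceil\le Np+1$ new vertices. Join each vertex of $V$ to $\D-2d$ of them, taking the new vertices in cyclic order. The graph remains simple and bipartite, with maximum degree $\D$.

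Suppose every edge is colored. Before this last step, color $c$ was free at $N(p+q_c)$ vertices of $V$, and at most $N^*$ of the new edges receive it. So it remains free at no fewer than $Nq_c-1$ vertices of $V$. But each vertex of $V$ ends with only $K-\D\le\eps K$ free colors. Thus $\avg_c\max(q_c,0)\le\eps+1/N$. Since $\sum_cq_c=0$ and $|q_c|\le1$,
\[
\|q\|^2\le\avg_c|q_c|\le2\eps+2/N\le3\eps .
\]
It follows that $\delta_1^2<\alpha_h^2\le3\eps+\mathbb P(\text{failure})$. With $\eps=\min(\eta,\delta_1^2/6)$, the process fails with probability at least $\delta_1^2/2$.

In the oblivious construction the shifts are independent of the colors, so by averaging some fixed choice of shifts has at least this failure probability. In both constructions, taking $\lceil\log^2\D\rceil$ disjoint copies raises it to at least $1-1/\D$, within the stated number of vertices.
\end{proof}

\section{Concluding remarks and open questions}

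Our results determine the two exponents but not the lower order factors. The logarithms in Theorems \ref{thm:obl} and \ref{thm:ada} come from union bounds and dyadic decompositions.

\begin{opq}
For fixed $\eps>0$, does the process succeed with high probability whenever $n=o(\D^2)$ and the adversary is oblivious, and whenever $n=o(\D^{3/2})$ and the adversary is adaptive?
\end{opq}

In Theorem \ref{thm:sharp}, $\eps$ depends on $\delta$, because each merge leaves part of the imbalance behind.

\begin{opq}
For a given small $\eps$, what is the least exponent $a$ such that an oblivious adversary can defeat a palette of size $(1+\eps)\D$ using $\D^{a+o(1)}$ vertices? We have shown that it is at least $2$ and tends to $2$ as $\eps\to0$.
\end{opq}

Finally, we made no attempt to optimize the dependence on $\eps$ in Section \ref{sec:conc}.

\begin{opq}
When $\D=\Omega(n)$, do $\D+\D^{1/2+o(1)}$ colors suffice in every fixed order?
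\end{opq}

\end{document}
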